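\documentclass[a4paper,reqno,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{mathrsfs}
\usepackage[T1]{fontenc}

\swapnumbers

\newtheoremstyle{newplain}{5pt}{5pt}{\itshape}{}{\rmfamily\scshape}{. ---}{.5em}{}
\newtheoremstyle{newremark}{5pt}{5pt}{\rmfamily}{}{\rmfamily\scshape}{. ---}{.5em}{}

\theoremstyle{newplain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}

\theoremstyle{newremark}
\newtheorem{Empty}[Theorem]{}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rn}{\R^n}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\calA}{\mathscr{A}}
\newcommand{\calH}{\mathscr{H}}
\newcommand{\calI}{\mathscr{I}}
\newcommand{\calL}{\mathscr{L}}
\newcommand{\calN}{\mathscr{N}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\veps}{\varepsilon}
\newcommand{\vphi}{\varphi}
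\newcommand{\defeq}{\mathrel{\mathop:}=}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rmdiv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\subset}{\subseteq}

\begin{document}

\title{Purely unrectifiable Cantor parts and the dual of BD}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Functions of bounded deformation, Cantor part, purely unrectifiable set,
integral geometric measure, dual space}

\subjclass[2010]{Primary 28A75, 26B30, 49Q15, 46E35}

\begin{abstract}
In every dimension $n \geq 2$, we construct continuous functions of bounded
deformation whose strain is nonzero and concentrated on a set that meets each
rectifiable curve in zero length. For an arbitrary homogeneous first order operator
$\calA$ with constant coefficients, we determine the values that the measures
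$\calA u$ take on purely $(n-1)$-unrectifiable sets. It follows that gradients are the
only such operators whose measures are always superpositions of hypersurfaces, and the
only ones for which a member of the dual of $BV^{\calA}$ is determined by its action
on $BV$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n \geq 2$ and let $\Omega \subset \Rn$ be nonempty, bounded, and open.
Ph.~Bouafia and Th.~De~Pauw \cite{BDP} represent the members of the dual of
$SBV(\Omega)$ by integrals over a space of germs of rectifiable hypersurfaces. Their
construction lies above the measure
\[
\calI^{n-1}(S) = \sup \left\{ \calH^{n-1}(S \cap \Gamma) : \Gamma \text{ is }
(n-1)\text{-rectifiable} \right\},
\]
the semi-finite version of the integral geometric measure, whose null sets are the
purely $(n-1)$-unrectifiable sets. Discarding those sets costs nothing, even in
$BV(\Omega)$. Indeed, the coarea formula writes $|Du|$, Cantor part included, as a
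superposition of rectifiable hypersurfaces, so that $|Du| \ll \calI^{n-1}$. In this
paper, we find out which first order operators share this property of the gradient.

The main case is the space $BD(\Omega)$ of functions of bounded deformation, i.e.\ of
those $u \in L^1(\Omega;\Rn)$ whose strain $Eu = \frac12(Du + Du^T)$ is a finite
measure. What is known about $Eu$ closely resembles the $BV$ theory:
\begin{itemize}
\item Its jump part is concentrated on a countably $(n-1)$-rectifiable set, \cite{ACD}.
\item It vanishes on the null sets of the integral geometric measure, in particular on
purely unrectifiable sets of $\sigma$-finite $\calH^{n-1}$-measure,
\cite[Corollary~1.4]{ADHR}.
\item The density of its singular part has the form $b \odot \nu$ of a jump across a
hyperplane, \cite{DPR}.
\end{itemize}
One would thus expect the Cantor part of $Eu$ to be made of hypersurfaces as well.
A.~Arroyo-Rabasa and A.~Skorobogatova \cite[\S 2]{ARS} point out that no such
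description is known outside of $BV$, and present the structure of the Cantor part as a
difficult open problem. See \cite{DPR.survey} for a survey.

We show that this expectation fails completely. According to Theorem~\ref{thm.BD},
every $u \in C^\infty_c(\Omega;\Rn)$ has a uniformly small perturbation whose
\emph{whole strain is concentrated on a purely $1$-unrectifiable set}. No nonzero part
of such a strain is a superposition of rectifiable sets, of any positive dimension.

We then turn to a general operator $\calA u = A(Du)$, where
$A \colon \Hom(\Rn,V) \to W$ is linear. No ellipticity is assumed. Let $V_A \subset V$
be the span of the ranges of the members of $\ker A$, and put
\begin{equation}
\label{eq.WA}
W_A \defeq A\big( \Hom(\Rn,V_A) \big).
\end{equation}
Theorem~\ref{thm.main} states that \emph{the values taken by the measures $\calA u$ on
purely $(n-1)$-unrectifiable sets are exactly the members of $W_A$}. This space is
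trivial only if $\calA u$ is, up to a linear isomorphism, the full gradient of a
projection of $u$. In every other case, $BV$ is not dense in the corresponding space
$BV^{\calA}$, and the dual of the latter contains functionals that live on an
$\calI^{n-1}$-null compact set, see Theorem~\ref{thm.dual}. For instance, there is a
nonzero member of $BD(\Omega)^*$ that vanishes on $BV(\Omega;\Rn) + SBD(\Omega)$.

Our constructions repeatedly push $\calA u$ onto thin parallel slabs. A step of size
$\veps$ forces a curve, or a hypersurface, to leave the slabs along a fraction of order
$\veps$ of its measure, whereas the mass of $\calA u$ grows by $o(\veps)$ only. For the
strain, this rests on the identity
\[
(\nu + \veps\tau) \odot (\nu - \veps\tau) = \nu \otimes \nu - \veps^2 \tau \otimes \tau ,
\]
whose left hand side is the strain of a jump across either of two distinct hyperplanes.
A general operator offers no such coincidence. The decisive example is the trace-free
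part of the gradient in dimension $n \geq 3$. There, we tilt the slabs along a
nonintegrable field of hyperplanes, and we pay for the tilt with multiples of the
identity matrix, which the operator does not see. All other operators reduce to the
trace-free gradient, by composition with members of $\ker A$.

The closest earlier results concern the failure of Korn's inequality in $L^1$, which
goes back to D.~Ornstein \cite{ORN}. S.~Conti, D.~Faraco, and F.~Maggi \cite{CFM}
derived this failure from iterated laminates. S.~Conti, M.~Focardi, and F.~Iurlano
\cite{CFI} constructed a member of $BD \setminus BV$ whose strain consists of a Cantor
part only. Those statements say that $Du$ is not a measure. They leave open whether the
singular part of $Eu$ is that of some other function, of bounded variation, which our
result rules out. Our basic step is the same lamination, and we use Ornstein's theorem
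as an ingredient. Three other ideas are borrowed. Detecting unrectifiability by small
functions with prescribed gradient comes from \cite{ACP,AM}. The exhaustion in
Lemma~\ref{exhaustion} follows G.~Alberti \cite{ALB}. Nonintegrability, as an
obstruction to decomposing a normal current, appears in the work of M.~Zworski
\cite{ZWO}, and A.~Schioppa \cite{SCH} obtained purely unrectifiable normal currents
from steps whose sizes are square summable but not summable.

We do not give a representation formula for the whole dual of $BV$ or of $BD$. What we
prove is that a formula for $BD$ must account for sets that $\calI^{n-1}$ ignores. Nor
do we classify operators of higher order, for which the answer is different: the
elliptic expression $\nabla \Delta u$ is a gradient, though it does not determine
$D^3u$ algebraically.

\begin{Empty}[Notations]
The spaces $V$ and $W$ are Euclidean, and $\be_1,\ldots,\be_n$ is the canonical basis
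of $\Rn$. The Lebesgue measure is $\calL^n$, and we write $|U|$ for $\calL^n(U)$. The
linear map $b \otimes \nu$ sends $x$ to $(\nu \cdot x) b$. Matrices carry the Euclidean
norm, $\Sym(n)$ consists of the symmetric ones, and $b \odot \nu$ is the symmetric part
of $b \otimes \nu$. For a $d \times d$ matrix $M$, we let
$M^\circ = M - d^{-1}(\tr M) I$, and we abbreviate $D^\circ u = (Du)^\circ$. The Banach
space $BV^{\calA}(\Omega)$ consists of those $u \in L^1(\Omega;V)$ such that $\calA u$
is a finite measure, with norm $\|u\|_1 + |\calA u|(\Omega)$. Functions in
$L^1(\Omega)$ are extended by zero to $\Rn$.

We fix a nondecreasing function $\omega \colon (0,\infty) \to (0,\infty)$ such that
$\omega(t)/t \to \infty$ as $t \to 0$, and we put
\[
\|w\|_\omega \defeq \|w\|_\infty + \sup_{x \neq y} \frac{|w(x)-w(y)|}{\omega(|x-y|)} .
\]
With $\omega(t) = t \log(e + 1/t)$, the functions that we construct are H\"older
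continuous of every exponent less than $1$.
\end{Empty}

\section{Results}

\begin{Empty}[Purely unrectifiable sets]
\label{pu}
A Borel set $S \subset \Rn$ is \textbf{purely $k$-unrectifiable} if
$\calH^k(S \cap f(\R^k)) = 0$ for every Lipschitz map $f \colon \R^k \to \Rn$. The
following facts are standard.
\begin{enumerate}
\item[(A)] If $S \subset \Omega$ is purely $(n-1)$-unrectifiable, then $|S| = 0$ and
$|Dv|(S) = 0$ for all $v \in BV(\Omega)$. This follows from Fubini's Theorem, the
coarea formula \cite[3.40]{AFP}, and the rectifiability of the reduced boundary
\cite[3.59]{AFP}.
\item[(B)] Conversely, if $|Dv|(S) = 0$ for every bounded $v \in BV(\Rn)$, then $S$ is
purely $(n-1)$-unrectifiable. Indeed, a rectifiable set is almost covered by countably
many bounded pieces of Lipschitz graphs, and each piece lies in the boundary of a
bounded Lipschitz domain, whose indicator function we may take as $v$.
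\item[(C)] By the area formula, $S$ is purely $1$-unrectifiable iff $\gamma' = 0$
almost everywhere on $\gamma^{-1}(S)$, for every Lipschitz $\gamma \colon \R \to \Rn$.
In that case, $S$ is purely $k$-unrectifiable for all $1 \leq k \leq n$, because the
partial derivatives of a Lipschitz map $f \colon \R^k \to \Rn$ vanish almost everywhere
on $f^{-1}(S)$.
\end{enumerate}
\end{Empty}

\begin{Empty}[Fast oscillations]
\label{osc}
We let $\la G \ra$ denote the mean value of a periodic function $G$. Two elementary
facts will be used throughout.
\begin{enumerate}
\item[(A)] If $G$ is a bounded Borel function on $\Rn$, periodic with respect to a
lattice, and $\rho \in L^1(\Rn)$, then
$\int \rho(x) G(x/\ell) \, dx \to \la G \ra \int \rho$ as $\ell \to 0$. This applies to
$G(x) = \kappa(\nu \cdot x)$, where $\nu \neq 0$ and $\kappa$ is $1$-periodic, in which
case $\la G \ra = \la \kappa \ra$.
\item[(B)] If functions $w_\ell$ have bounded Lipschitz constants and tend to $0$
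uniformly, then $\|w_\ell\|_\omega \to 0$.
\end{enumerate}
\end{Empty}

\begin{Empty}[Admissible vectors]
\label{adm}
We say that $a \in W$ is \textbf{$k$-admissible} for $\calA$ if the following holds.
For each open cube $Q$ and each $\delta > 0$, there are a continuous
$w \colon \Rn \to V$ vanishing outside $Q$, a function $r \in L^1(Q;W)$, and a
$W$-valued measure $\sigma$ concentrated on a compact purely $k$-unrectifiable subset
of $Q$, such that
\[
\calA w = \sigma + (r - a \ind_Q) \calL^n, \qquad \|w\|_\omega \leq \delta, \qquad
\|r\|_1 \leq \delta |Q|, \qquad |\sigma|(Q) \leq 2 |a| |Q| .
\]
Here and below, such equations hold in the sense of distributions on $\Rn$. The next
lemma gets rid of the remainder $r$.
\end{Empty}

\begin{Lemma}
\label{exhaustion}
Assume that the $k$-admissible vectors span $W$. There is a constant $C$ with the
following property. For all $g \in L^1(\Omega;W)$ and $\delta > 0$, there are a
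continuous $w \colon \Rn \to V$ vanishing outside $\Omega$ and a measure $\sigma$,
concentrated on a countable union of compact purely $k$-unrectifiable subsets of
$\Omega$, such that
\begin{equation}
\label{eq.conc}
\calA w = \sigma - g \calL^n, \qquad \|w\|_\omega \leq \delta, \qquad
|\sigma|(\Omega) \leq C \|g\|_1 .
\end{equation}
\end{Lemma}

\begin{proof}
Fix a basis of $W$ made of $k$-admissible vectors, and approximate the coordinates of
$g$ by step functions. We obtain a finite sum $\bar{g} = \sum_j t_j a_j \ind_{Q_j}$,
where $t_j \in \R$, each $a_j$ belongs to the basis, and each $Q_j \subset \Omega$ is
an open cube, such that
\[
\|g - \bar{g}\|_1 \leq \tfrac14 \|g\|_1 \qquad \text{and} \qquad
\sum_j |t_j| |a_j| |Q_j| \leq C_0 \|g\|_1 .
\]
The constant $C_0$ depends only on the basis. Apply \ref{adm} to each pair
$(a_j,Q_j)$ with a sufficiently small tolerance, multiply by $t_j$, and add up. This
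gives $w_1$, $\sigma_1$, and $g_1 \in L^1(\Omega;W)$ such that
\[
\calA w_1 = \sigma_1 - (g - g_1)\calL^n, \quad \|w_1\|_\omega \leq \tfrac12 \delta,
\quad \|g_1\|_1 \leq \tfrac12 \|g\|_1, \quad |\sigma_1|(\Omega) \leq 2 C_0 \|g\|_1 .
\]
Repeat this with $g_1$ and $\delta/2$ in place of $g$ and $\delta$, and so on. The
series $w = \sum_i w_i$ and $\sigma = \sum_i \sigma_i$ converge, uniformly and in total
variation respectively, and they satisfy \eqref{eq.conc} with $C = 4C_0$.
\end{proof}

We deal with the strain first.

\begin{Lemma}
\label{adm.E}
For each unit vector $\nu \in \Rn$, the matrix $a = \nu \otimes \nu$ is $1$-admissible
for $E$.
\end{Lemma}

\begin{proof}
Let $Q$ and $\delta$ be given, and put $c \defeq \min\{1,\delta/18\}$. Let the sequence
$\tau_1,\tau_2,\ldots$ run periodically through an orthonormal basis of $\nu^\perp$.
With $\veps_j \defeq c/j$, we define
\[
\nu_{2j-1} = b_{2j} \defeq \nu + \veps_j \tau_j, \qquad
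\nu_{2j} = b_{2j-1} \defeq \nu - \veps_j \tau_j .
\]
For $k \in \{2j-1,2j\}$, we have
$b_k \odot \nu_k = a - \veps_j^2 \tau_j \otimes \tau_j$. Therefore,
\begin{equation}
\label{eq.square}
\sum_k |b_k \odot \nu_k - a| \leq 4c^2 .
\end{equation}

\emph{The construction.} Let $J_k \defeq [0,2^{-k-1}] + \Z$. Choose smooth
$1$-periodic functions $\kappa_k \geq 0$ and $0 \leq \eta_k \leq 1$ such that
$\spt \kappa_k \subset J_k$, $\la \kappa_k \ra = 1$, $\eta_k = 1$ on $J_k$, and
$\la \eta_k \ra \leq 2^{-k}$. Let $H_k$ and $G_k$ be primitives of $\kappa_k - 1$ and
$\eta_k - \la \eta_k \ra$, respectively; both are periodic. We start from
$\chi_0 \defeq 1$ and from some $\rho_0 \in C^\infty_c(Q)$ with $0 \leq \rho_0 \leq 1$
and $\|\ind_Q - \rho_0\|_1 \leq c|Q|$. For a number $\ell_k > 0$ to be chosen, we write
$t_k(x) \defeq \nu_k \cdot x/\ell_k$ and define inductively
\begin{align*}
\rho_k & \defeq \rho_{k-1} \, \kappa_k(t_k), &
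\vphi_k & \defeq \ell_k \, \rho_{k-1} \, H_k(t_k) \, b_k, \\
\chi_k & \defeq \chi_{k-1} \, \eta_k(t_k), &
h_k & \defeq \ell_k \, \chi_{k-1} \, G_k(t_k).
\end{align*}
Differentiating, we find that $E\vphi_k = (\rho_k - \rho_{k-1}) a + r_k$, where
\[
r_k \defeq (\rho_k - \rho_{k-1})(b_k \odot \nu_k - a)
+ \ell_k H_k(t_k) \, b_k \odot \nabla \rho_{k-1},
\]
and that
\[
\nabla h_k = \chi_k \nu_k - \la \eta_k \ra \chi_{k-1} \nu_k
+ \ell_k G_k(t_k) \nabla \chi_{k-1} .
\]
Note that $|\nu_k| \leq 2$ and that $\nabla \chi_{k-1}$ is bounded. By \ref{osc}, we
can choose $\ell_k$ so small that
\begin{gather}
\|\rho_k\|_1 < 2|Q|, \qquad \|\vphi_k\|_\omega \leq 2^{-k}\delta, \qquad
\|r_k\|_1 \leq \left( 4 |b_k \odot \nu_k - a| + 2^{-k} c \right) |Q|, \notag \\
\|h_k\|_\infty \leq 2^{-k}, \qquad
\|\nabla h_k - \chi_k \nu_k\|_\infty \leq 3 \cdot 2^{-k} . \label{eq.h}
\end{gather}
Put $w \defeq \sum_k \vphi_k$ and $r \defeq (\ind_Q - \rho_0)a + \sum_k r_k$. Then
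$\|w\|_\omega \leq \delta$, and \eqref{eq.square} yields
$\|r\|_1 \leq 18c|Q| \leq \delta|Q|$. Since
\[
E(\vphi_1 + \cdots + \vphi_k) = (\rho_k - \rho_0) a + r_1 + \cdots + r_k ,
\]
the measures $\rho_k a \calL^n$ converge, as distributions, to
$\sigma \defeq Ew - (r - a\ind_Q)\calL^n$. Thus, $\sigma$ is a measure of total
variation at most $2|Q|$, supported in the compact set
\[
K \defeq \spt \rho_0 \cap \bigcap_k \{ t_k \in J_k \} .
\]

\emph{The set $K$ is purely $1$-unrectifiable.} The functions $\chi_k$ decrease to some
$\chi \geq 0$, and $\chi = 1$ on $K$. Given a Lipschitz map $\gamma \colon \R \to \Rn$
and $\psi \in C^1_c(\R)$, we consider the vectors
\[
y_k \defeq \int_\R \psi \, \chi_k(\gamma) \, \gamma' \, dt, \qquad
y \defeq \lim_k y_k = \int_\R \psi \, \chi(\gamma) \, \gamma' \, dt .
\]
Because $\chi_k$ is monotone in $k$, we have $\sum_k |y_{k+1} - y_k| < \infty$. On the
other hand, \eqref{eq.h} and an integration by parts show that
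\[
\nu_k \cdot y_k = - \int_\R \psi' \, h_k(\gamma) \, dt + O(2^{-k}) = O(2^{-k}) .
\]
Letting $k \to \infty$, we get $\nu \cdot y = 0$. Furthermore,
\[
(\nu_k - \nu_{k+1}) \cdot y_k
= \nu_k \cdot y_k - \nu_{k+1} \cdot y_{k+1} + \nu_{k+1} \cdot (y_{k+1} - y_k)
\]
is the general term of an absolutely convergent series. Keeping only the odd indices,
we obtain
\[
\sum_j \veps_j \, |\tau_j \cdot y_{2j-1}| < \infty .
\]
If $\tau$ belongs to the chosen basis of $\nu^\perp$, the sum of the $\veps_j$ over
those $j$ with $\tau_j = \tau$ is infinite. Hence, $\tau \cdot y = 0$. We have shown
that $y = 0$. As $\psi$ is arbitrary, $\chi(\gamma)\gamma' = 0$ almost everywhere, and
\ref{pu}(C) applies.
\end{proof}

\begin{Theorem}
\label{thm.BD}
For all $g \in L^1(\Omega;\Sym(n))$ and $\delta > 0$, there are a continuous
$w \colon \Rn \to \Rn$ vanishing outside $\Omega$ and a measure $\sigma$, concentrated
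on a countable union of compact purely $1$-unrectifiable subsets of $\Omega$, such that
\[
Ew = \sigma - g\calL^n, \qquad \|w\|_\omega \leq \delta, \qquad
|\sigma|(\Omega) \leq C(n) \|g\|_1 .
\]
In particular, each $u_0 \in C^\infty_c(\Omega;\Rn)$ is the uniform limit of a bounded
sequence in $BD(\Omega)$ of continuous functions, vanishing outside $\Omega$, whose
strains are concentrated on a purely $1$-unrectifiable set.
\end{Theorem}

\begin{proof}
The matrices $\nu \otimes \nu$ span $\Sym(n)$, so that the first assertion follows from
Lemmas~\ref{exhaustion} and~\ref{adm.E}. For the second one, take $g = Eu_0$ and
observe that $E(u_0 + w) = \sigma$.
\end{proof}

\begin{Remark}
Let $u = u_0 + w$ be as above, with $\delta < \|u_0\|_\infty$. As $u$ is nonzero and
compactly supported, $Eu \neq 0$. As $u$ is continuous and $Eu$ is singular, $Eu$
coincides with its Cantor part. By \ref{pu}(C), $|Eu|$ is singular with respect to
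every superposition of $k$-rectifiable measures, $1 \leq k \leq n$, and thus with
respect to $|Dv|$ for every $v \in BV(\Omega)$. Moreover, the decomposability bundle of
$|Eu|$, in the sense of \cite{AM}, is trivial. It then follows from
\cite[Theorem~1.1]{AM} that some Lipschitz function has no directional derivative, in
any direction, at $|Eu|$-almost every point.
\end{Remark}

\begin{Empty}[The trace-free gradient]
\label{ornstein}
We now consider the operator $D^\circ$, with $V = \Rn$ and $W$ the space of trace-free
matrices. We let
\[
\calN \defeq \{ b \otimes \nu : b, \nu \in \Rn \setminus \{0\} \text{ and }
b \cdot \nu = 0 \} .
\]
This set spans $W$, because it contains $\be_i \otimes \be_j$ and
$(\be_i + \be_j) \otimes (\be_i - \be_j)$ for $i \neq j$.

We will use Ornstein's theorem \cite{ORN}, in the vector-valued form of
\cite[Theorem~1.3]{KK}: if $A_1$ and $A_2$ are linear maps defined on the $d \times d$
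matrices and $\|A_2(Dh)\|_1 \leq C \|A_1(Dh)\|_1$ for all
$h \in C^\infty_c(\R^d;\R^d)$, then $A_2$ factors linearly through $A_1$. Now, the
trace of $M$ is not a function of $M^\circ$. After rescaling and periodizing, we
infer that for all $d \geq 1$ and $\theta > 0$ there is a smooth $\Z^d$-periodic map
$h \colon \R^d \to \R^d$ such that
\[
\la |\rmdiv h| \ra = d \qquad \text{and} \qquad \la |D^\circ h| \ra \leq \theta .
\]
When $d = 1$, this is obvious, as $D^\circ h = 0$.

The next lemma describes the tilt. In conclusion (3), the field $Z$ is tangent to the
hyperplanes $\nu^\perp$, and yet it drifts on average in an arbitrary direction. The
drift is $\veps$, whereas the cost in (1) and (2) is only $\theta\veps$.
\end{Empty}

\begin{Lemma}
\label{tilt}
Let $n \geq 3$ and $0 < \theta \leq 1$. There are $0 < \veps(\theta) \leq 1$ and a
smooth periodic map $\Phi \colon \Rn \to \Rn$ with the following property. For each
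$0 < \veps \leq \veps(\theta)$ and each unit vector $z \in \Rn$, there are smooth
fields $b, \nu, Z \colon \Rn \to \Rn$, with the same periods as $\Phi$, such that
\begin{enumerate}
\item $b \otimes \nu \in \calN$ everywhere and
$\la |b \otimes \nu| \ra \leq 1 + \theta\veps/2$;
\item $\la | \be_2 \otimes \be_1 + \veps D^\circ \Phi - b \otimes \nu | \ra
\leq \theta\veps/2$;
\item $\rmdiv Z = 0$, $Z \cdot \nu = 0$, $\la Z \ra = \veps z$, and $|Z| \leq 14$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We write $x = (x_1,x_2,y)$, and we identify the space $\R^{n-2}$ of the variable $y$
with the span of $\be_3,\ldots,\be_n$. By \ref{ornstein}, there is a smooth periodic
$h \colon \R^{n-2} \to \R^{n-2}$ such that $c \defeq (n-2)^{-1}\rmdiv h$ satisfies
$\la |c| \ra = 1$, and $\la |D^\circ h| \ra \leq \theta/8$. Note that $\la c \ra = 0$.
Smoothing the sign of $c$ and subtracting the mean value, we obtain a smooth periodic
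function $G(y)$ such that
\[
\la G \ra = 0, \qquad |G| \leq 2, \qquad \la cG \ra \geq \tfrac12 .
\]
Let $Y \colon \R^{n-2} \to \R^{n-2}$ be a smooth periodic solution of $\rmdiv Y = G$.
We fix $L \geq 1$ so large that $\|h\|_\infty \leq L\theta/8$ and
$\|Y\|_\infty \leq L$, and we define
\begin{align*}
\Phi & \defeq 2L \sin(x_2/L) \, c(y) \, \be_2 + \cos(x_2/L) \, h(y), \\
s & \defeq \cos(x_2/L) \, c(y), \\
\tau & \defeq s \, \be_2 + 2L \sin(x_2/L) \, \nabla c(y), \\
F & \defeq \cos(x_2/L) \, G(y) \, \be_2 + L^{-1} \sin(x_2/L) \, Y(y) .
\end{align*}
These are periodic with respect to $\Z \times 2\pi L\Z \times \Z^{n-2}$, and none of
them depends on $x_1$. Choose $\veps(\theta) \leq 1$ such that
$\veps(\theta)\|\tau\|^2_\infty \leq \theta/4$ and
$13\veps(\theta)\|\tau\|_\infty \leq 1$.

A direct computation gives
\[
D\Phi = sI + \be_2 \otimes \tau - s \, \be_1 \otimes \be_1 + P,
\]
where
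\[
P \defeq \cos(x_2/L) \, D^\circ h(y) - L^{-1} \sin(x_2/L) \, h(y) \otimes \be_2 .
\]
Both $P$ and $\be_2 \otimes \tau - s\,\be_1 \otimes \be_1$ are trace-free, so that
their sum is $D^\circ \Phi$. Also, $\la |P| \ra \leq \theta/4$. Put
\[
b \defeq \be_2 - \veps s \, \be_1 \qquad \text{and} \qquad
\nu \defeq \be_1 + \veps\tau .
\]
Since $\tau \cdot \be_1 = 0$ and $\tau \cdot \be_2 = s$, these vectors are nonzero and
orthogonal, and $|b||\nu| \leq 1 + \veps^2|\tau|^2$. This proves (1). Conclusion (2)
follows from
\[
\be_2 \otimes \be_1 + \veps D^\circ \Phi - b \otimes \nu
= \veps P + \veps^2 s \, \be_1 \otimes \tau .
\]

We turn to (3). The field $F$ satisfies $\rmdiv F = 0$, $\la F \ra = 0$, and
$|F| \leq 3$. Moreover,
\[
\la \tau \cdot F \ra = \tfrac12 \la cG \ra + \la \nabla c \cdot Y \ra
= - \tfrac12 \la cG \ra \leq - \tfrac14 .
\]
Write $z = z_1\be_1 + z'$ with $z' \perp \be_1$, and define
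\[
Z_0 \defeq \veps z' - \frac{z_1}{\la \tau \cdot F \ra} F, \qquad
Z \defeq Z_0 - \veps (\tau \cdot Z_0) \, \be_1 .
\]
Then $|Z_0| \leq 13$ and $|Z| \leq 14$. We have $Z \cdot \nu = 0$, because
$Z_0 \perp \be_1$, and $\rmdiv Z = 0$, because $\tau \cdot Z_0$ does not depend on
$x_1$. Finally, $\la \tau \ra = 0$ implies $\la \tau \cdot Z_0 \ra = -z_1$, whence
$\la Z \ra = \veps z' + \veps z_1 \be_1 = \veps z$.
\end{proof}

\begin{Lemma}
\label{step}
Let $n \geq 3$, $0 < \theta \leq 1$, and $0 < \veps \leq \veps(\theta)$. Let
$U \subset \Rn$ be nonempty, bounded, and open, let $M \in \calN$, let $z$ be a unit
vector, and let $\delta > 0$. There are a Lipschitz map $\vphi \colon \Rn \to \Rn$ with
compact support in $U$, a field $X \in C^\infty_c(U;\Rn)$, finitely many disjoint open
sets $U_j$ with closures in $U$, and matrices $M_j \in \calN$, such that
\begin{enumerate}
\item $\|\vphi\|_\omega \leq \delta$ and $\sum_j |U_j| \leq \delta$;
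\item $\big\| M\ind_U + D^\circ\vphi - \sum_j M_j \ind_{U_j} \big\|_1
\leq \theta\veps |M||U|$;
\item $\sum_j |M_j||U_j| \leq (1 + \theta\veps)|M||U|$;
\item $\|X\|_\infty \leq 30$, $\|\rmdiv X\|_1 \leq \delta$, and
$|X - \veps z| \leq \delta$ on $\bigcup_j U_j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The statement is unaffected by multiplying $M$ by a positive number, or by applying the
same orthogonal transformation to the domain and to the target. Thus, we may assume that
$M = \be_2 \otimes \be_1$. Let $\Phi$, $b$, $\nu$, and $Z$ be given by
Lemma~\ref{tilt}, and abbreviate $t \defeq \theta\veps|U|/8$.

\emph{Tilting.} The periodic field $B \defeq \veps z - Z$ has zero mean and zero
divergence. Hence, $B = \rmdiv \Xi$, row by row, for the smooth periodic skew-symmetric
matrix field $\Xi_{ik} \defeq \Delta^{-1}(\partial_k B_i - \partial_i B_k)$. Choose
$\chi \in C^\infty_c(U)$, $0 \leq \chi \leq 1$, equal to $1$ on an open set $U'$ such
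that $(2 + \|D\Phi\|_\infty)|U \setminus U'| < t$. For $\ell > 0$, we put
\[
\vphi' \defeq \veps\ell \, \chi \, \Phi(\cdot/\ell), \qquad
X' \defeq \ell \rmdiv \big( \chi \, \Xi(\cdot/\ell) \big), \qquad
N \defeq (b \otimes \nu)(\cdot/\ell) .
\]
Then $\rmdiv X' = 0$ and $X' = \veps z - Z(\cdot/\ell)$ on $U'$. By \ref{osc} and
Lemma~\ref{tilt}, we can fix $\ell$ so small that $\|\vphi'\|_\omega \leq \delta/2$,
$\|X'\|_\infty \leq 16$,
\begin{equation}
\label{eq.tilt}
\| M\ind_U + D^\circ\vphi' - N\ind_{U'} \|_1 < 5t, \qquad \text{and} \qquad
\|N\ind_{U'}\|_1 < |U| + 5t .
\end{equation}

\emph{Freezing the coefficients.} We denote by $b_j$, $\nu_j$, $Z_j$, and
$N_j = b_j \otimes \nu_j$ the values of $b(\cdot/\ell)$, $\nu(\cdot/\ell)$,
$Z(\cdot/\ell)$, and $N$ at the center of a cube $Q_j$. By uniform continuity, there
are finitely many disjoint open cubes $Q_j \subset U'$ such that
$|Z(\cdot/\ell) - Z_j| \leq \delta$ on $Q_j$ and
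\begin{equation}
\label{eq.freeze}
\Big\| N\ind_{U'} - \sum_j N_j \ind_{Q_j} \Big\|_1 < t .
\end{equation}
Next, choose $\chi_j \in C^\infty_c(Q_j)$, $0 \leq \chi_j \leq 1$, equal to $1$ on an
open cube $Q_j'$, with $2\sum_j |N_j||Q_j \setminus Q_j'| < t$. Then, choose
$0 < \lambda < 1/4$ so small that
\[
\lambda|U| < \delta \qquad \text{and} \qquad
2\lambda \sum_j \|Z_j \cdot \nabla\chi_j\|_1 < \delta .
\]

\emph{Forming the slabs.} Let $J \defeq (0,\lambda) + \Z$ and
$\kappa \defeq \lambda^{-1}\ind_J$, and let $H$ be a primitive of $\kappa - 1$. Let
$0 \leq \eta \leq 1$ be a smooth $1$-periodic function such that $\eta = 1$ on $J$ and
$\la \eta \ra \leq 2\lambda$. For $\ell' > 0$, we write
$t_j(x) \defeq \nu_j \cdot x/\ell'$ and define
\begin{align*}
\vphi & \defeq \vphi' + \ell' \sum_j \chi_j \, H(t_j) \, b_j, &
U_j & \defeq Q_j' \cap \{ t_j \in J \}, \\
X & \defeq X' + \sum_j \chi_j \, \eta(t_j) \, Z_j, &
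M_j & \defeq \lambda^{-1} N_j .
\end{align*}
We check that the conclusions hold when $\ell'$ is small. By \ref{osc}(A), we have
$|U_j| \to \lambda|Q_j'|$ as $\ell' \to 0$. Together with \ref{osc}(B), this gives (1).
Together with \eqref{eq.tilt} and \eqref{eq.freeze}, it shows that the left hand side
of (3) has a limit less than $|U| + 6t$. This gives (3).

Since $N_j$ is trace-free, we have, uniformly as $\ell' \to 0$,
\[
D^\circ(\vphi - \vphi') = \sum_j \chi_j \, (\kappa(t_j) - 1) N_j + O(\ell') .
\]
The function $N_j\ind_{Q_j} + \chi_j(\kappa(t_j) - 1)N_j - M_j\ind_{U_j}$ vanishes
outside $Q_j \setminus Q_j'$, where its norm is at most $(1 + \kappa(t_j))|N_j|$. By
\ref{osc}(A), the sum of the $L^1$ norms of these functions is eventually less than
$t$. In view of \eqref{eq.tilt} and \eqref{eq.freeze}, the left hand side of (2) is
eventually less than $8t$, as required.

Finally, $|X| \leq 16 + 14$, and $X = \veps z - Z(\cdot/\ell) + Z_j$ on $U_j$. Since
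$Z_j \cdot \nu_j = 0$, we have
\[
\rmdiv X = \sum_j \eta(t_j) \, Z_j \cdot \nabla\chi_j ,
\]
whose $L^1$ norm is eventually less than $\delta$, by \ref{osc}(A) and the choice of
$\lambda$. This is (4).
\end{proof}

\begin{Lemma}
\label{adm.dev}
If $n \geq 3$, then each $M \in \calN$ is $(n-1)$-admissible for $D^\circ$.
\end{Lemma}

\begin{proof}
We may assume that $|M| = 1$. Let a cube $Q$ and $0 < \delta \leq 1$ be given. We
define sequences $\theta_k$, $\veps_k$, and $z_k$ by consecutive blocks. For
$i \geq 1$, put $\bar\theta_i \defeq 2^{-i}\delta/(2n)$ and pick an integer
$m_i \geq 1/\veps(\bar\theta_i)$. The $i$-th block consists of $nm_i$ indices $k$, for
which $\theta_k = \bar\theta_i$, $\veps_k = 1/m_i$, and $z_k$ runs $m_i$ times through
$\be_1,\ldots,\be_n$. Thus,
\begin{equation}
\label{eq.blocks}
\sum_k \theta_k\veps_k = \frac{\delta}{2} \qquad \text{and} \qquad
\sum_{k \,:\, z_k = \be_p} \veps_k = \infty \quad \text{for } p = 1,\ldots,n .
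\end{equation}

\emph{The construction.} We start with $O_0 \defeq Q$ and $f_0 \defeq M\ind_Q$. Suppose
that $O_{k-1}$ is the union of finitely many disjoint open sets, on each of which
$f_{k-1}$ is a constant belonging to $\calN$, and that $f_{k-1} = 0$ elsewhere. We
apply Lemma~\ref{step} in each of those sets, with $\theta_k$, $\veps_k$, $z_k$, and a
sufficiently small tolerance, and we add up the outcomes. We obtain $O_k$ and $f_k$ of
the same kind, with $\overline{O_k} \subset O_{k-1}$, as well as $\vphi_k$ and $X_k$,
compactly supported in $O_{k-1}$, such that
\begin{gather*}
\|\vphi_k\|_\omega \leq 2^{-k}\delta, \qquad |O_k| \leq 2^{-k}, \qquad
\|f_k\|_1 \leq (1 + \theta_k\veps_k)\|f_{k-1}\|_1, \\
\|X_k\|_\infty \leq 30, \qquad \|\rmdiv X_k\|_1 \leq 2^{-k}, \qquad
|X_k - \veps_k z_k| \leq 2^{-k} \text{ on } O_k,
\end{gather*}
and such that $r_k \defeq f_{k-1} + D^\circ\vphi_k - f_k$ satisfies
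$\|r_k\|_1 \leq \theta_k\veps_k\|f_{k-1}\|_1$. By \eqref{eq.blocks}, we have
$\|f_k\|_1 \leq 2|Q|$ and $\sum_k \|r_k\|_1 \leq \delta|Q|$. Put
$w \defeq \sum_k \vphi_k$ and $r \defeq \sum_k r_k$. Since
\[
D^\circ(\vphi_1 + \cdots + \vphi_k) = f_k - f_0 + r_1 + \cdots + r_k ,
\]
the measures $f_k\calL^n$ converge, as distributions, to
$\sigma \defeq D^\circ w - (r - M\ind_Q)\calL^n$. Thus, $\sigma$ is a measure of total
variation at most $2|Q|$, supported in the compact set
\[
K \defeq \bigcap_{k \geq 1} \overline{O_k} = \bigcap_{k \geq 1} O_k .
\]

\emph{The set $K$ is purely $(n-1)$-unrectifiable.} Let $v \in BV(\Rn)$ be bounded and
let $\psi \in C^1_c(\Rn)$. The numbers
\[
I_k \defeq \int \psi \, X_k \cdot dDv
= - \int v \, ( \psi \rmdiv X_k + \nabla\psi \cdot X_k ) \, d\calL^n
\]
are $O(2^{-k} + |O_{k-1}|)$, and hence summable. The vectors
$y_k \defeq \int_{O_k} \psi \, dDv$ converge to $y \defeq \int_K \psi \, dDv$. Moreover,
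\[
|I_k - \veps_k z_k \cdot y_k| \leq \|\psi\|_\infty
\left( 2^{-k} |Dv|(\Rn) + 30 \, |Dv|(O_{k-1} \setminus O_k) \right).
\]
The right hand side is summable, because the sets $O_{k-1} \setminus O_k$ are disjoint.
Therefore, $\sum_k \veps_k |z_k \cdot y_k| < \infty$, and \eqref{eq.blocks} forces
$y = 0$. As $\psi$ is arbitrary, $|Dv|(K) = 0$, and \ref{pu}(B) applies.
\end{proof}

We can now treat an arbitrary operator $\calA u = A(Du)$. The subspace $W_A$ was
defined in \eqref{eq.WA}.

\begin{Theorem}
\label{thm.main}
The following hold.
\begin{enumerate}
\item If $u \in BV^{\calA}(\Omega)$ and $S \subset \Omega$ is a purely
$(n-1)$-unrectifiable Borel set, then $\calA u(S) \in W_A$.
\item For all $g \in L^1(\Omega;W_A)$ and $\delta > 0$, there are a continuous
$w \colon \Rn \to V$ vanishing outside $\Omega$ and a measure $\sigma$, concentrated on
a countable union of compact purely $(n-1)$-unrectifiable subsets of $\Omega$, such
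that
\[
\calA w = \sigma - g\calL^n, \qquad \|w\|_\omega \leq \delta, \qquad
|\sigma|(\Omega) \leq C(A)\|g\|_1 .
\]
\end{enumerate}
Consequently, $W_A$ is exactly the set of all values $\calA u(S)$, with $u$ and $S$ as
in (1).
\end{Theorem}

\begin{proof}
(1) Let $\pi$ be the orthogonal projection of $V$ onto $V_A^\perp$. Since $\pi R = 0$
for all $R \in \ker A$, there is a linear map $T$, defined on the range of $A$, such
that $T(A(M)) = \pi M$ for all $M \in \Hom(\Rn,V)$. The measure $\calA u$ takes its
values in the range of $A$, and $D(\pi u) = T(\calA u)$. Thus,
$\pi u \in BV(\Omega;V)$, and \ref{pu}(A) implies that $T(\calA u(S)) = 0$. If we write
$\calA u(S) = A(M)$, this means that $\pi M = 0$, i.e.\ $M \in \Hom(\Rn,V_A)$.

(2) We first observe that the conclusion holds for $D^\circ$ and for every integrable
$g$ with trace-free values. If $n \geq 3$, this follows from Lemmas~\ref{exhaustion}
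and~\ref{adm.dev}. If $n = 2$, let $\Lambda$ be the rotation by a right angle. For each
$2 \times 2$ matrix $M$, the symmetric part of $\Lambda M$ is $\Lambda M^\circ$. Hence,
$E(\Lambda w) = \Lambda D^\circ w$, and it suffices to apply Theorem~\ref{thm.BD} to
$\Lambda g$.

In general, let $R_1,\ldots,R_m$ be a basis of $\ker A$. The space $\Hom(\Rn,V_A)$ is
spanned by the maps $(R_i x) \otimes \nu = R_i(x \otimes \nu)$, for $x,\nu \in \Rn$.
Furthermore, $A(R_i) = 0$ implies that
\begin{equation}
\label{eq.factor}
A(R_i M) = A(R_i M^\circ) \qquad \text{for every } n \times n \text{ matrix } M .
\end{equation}
Therefore, $(M_1,\ldots,M_m) \mapsto \sum_i A(R_iM_i)$ maps the $m$-tuples of
trace-free matrices onto $W_A$. Using a linear right inverse, we write
$g = \sum_i A(R_i g_i)$, where $g_i$ is trace-free and $\|g_i\|_1 \leq C(A)\|g\|_1$. By
the preceding paragraph, we can solve $D^\circ w_i = \sigma_i - g_i\calL^n$, with
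$\|w_i\|_\omega$ as small as we please. Then, by \eqref{eq.factor}, the function
$w \defeq \sum_i R_i w_i$ satisfies
\[
\calA w = \sum_i A(R_i D^\circ w_i) = \sum_i A(R_i\sigma_i) - g\calL^n ,
\]
and $\sigma \defeq \sum_i A(R_i\sigma_i)$ has the required properties.

As for the last assertion, $w$ has compact support, so that $\calA w(\Rn) = 0$. If $S$
is the union of compact sets on which $\sigma$ is concentrated, then $|S| = 0$ and
$\calA w(S) = \sigma(\Omega) = \int_\Omega g \, d\calL^n$. The latter is an arbitrary
member of $W_A$.
\end{proof}

\begin{Remark}
If $V_A = V$, then (2) applies to $g = \calA u_0$ for every
$u_0 \in C^\infty_c(\Omega;V)$, and the whole measure $\calA(u_0 + w)$ is concentrated
on a purely $(n-1)$-unrectifiable set. This is the case for $E$, for its trace-free
part, and for $D^\circ$.

In contrast with Theorem~\ref{thm.BD}, the dimension $n-1$ cannot be lowered in
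general. Let $n \geq 3$, assume that $D^\circ u$ is a finite measure, and let $\xi$ be
a unit vector. The derivatives of $\xi \cdot u$ in the directions of $\xi^\perp$ are
components of $D^\circ u$. Thus, $\xi \cdot u$ has bounded variation on almost every
hyperplane orthogonal to $\xi$, and those derivatives are the integrals of the
derivatives of the restrictions. By \ref{pu}(A) in dimension $n-1$, they vanish on
purely $(n-2)$-unrectifiable sets. So does $D^\circ u$, since $\calN$ spans the
trace-free matrices.
\end{Remark}

We close with the consequences for dual spaces.

\begin{Theorem}
\label{thm.dual}
The following are equivalent.
\begin{enumerate}
\item $\ker A = \Hom(\Rn,V_0)$ for some subspace $V_0$ of $V$.
\item $|\calA u| \ll \calI^{n-1}$ for every $u \in BV^{\calA}(\Omega)$.
\item $BV(\Omega;V)$ is dense in $BV^{\calA}(\Omega)$.
\item Each member of $BV^{\calA}(\Omega)^*$ is determined by its restriction to
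$BV(\Omega;V)$.
\end{enumerate}
If they fail, then there are $a \in W$ and a compact set $K \subset \Omega$ with
$\calI^{n-1}(K) = 0$ such that
\[
\alpha(u) \defeq \int_K a \cdot d\calA u
\]
defines a nonzero member of $BV^{\calA}(\Omega)^*$. In particular, some nonzero member
of $BD(\Omega)^*$ vanishes on $BV(\Omega;\Rn) + SBD(\Omega)$.
\end{Theorem}

\begin{proof}
The inclusion $\ker A \subset \Hom(\Rn,V_A)$ always holds, and the reverse inclusion
means that $W_A = \{0\}$. Thus, (1) is equivalent to $W_A = \{0\}$.

Assume (1). Then (2) follows from Theorem~\ref{thm.main}(1), applied to the Borel
subsets of an $\calI^{n-1}$-null set. Let $u \in BV^{\calA}(\Omega)$ and let $\pi$ be
as in the proof of that theorem. We saw that $\pi u \in BV(\Omega;V)$. The function
$u - \pi u$ is an $L^1$ limit of members of $C^\infty_c(\Omega;V_A)$, and $\calA$
annihilates all functions with values in $V_A$. This proves (3), which implies (4).

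Assume that (1) fails. Pick $0 \neq a \in W_A$ and apply Theorem~\ref{thm.main}(2) to
$g = a\ind_\Omega$. We have $a \cdot \sigma(\Omega) = |a|^2|\Omega| > 0$, and $\sigma$
is concentrated on an increasing union of compact purely $(n-1)$-unrectifiable sets.
One of them, say $K$, satisfies $a \cdot \sigma(K) > 0$. Since $|K| = 0$, we get
$\alpha(w) = a \cdot \sigma(K) > 0$. Hence, (2) fails. The functional $\alpha$ is
continuous and, by \ref{pu}(A), it vanishes on $BV(\Omega;V)$. Hence, (3) and (4) fail
as well.

Finally, (1) fails for $E$, because the skew-symmetric matrices form a proper subspace
and their ranges span $\Rn$. If $u \in SBD(\Omega)$, then $Eu$ is the sum of a measure
absolutely continuous with respect to $\calL^n$ and of a measure absolutely continuous
with respect to $\calH^{n-1}$ restricted to a countably $(n-1)$-rectifiable set,
\cite{ACD}. Neither of them charges $K$, so that $\alpha(u) = 0$.
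\end{proof}

\end{document}
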